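\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\gn}{\mathfrak{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\title{The Weyl bound for Koecher--Maass series\\ of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a Siegel cusp form of degree $n$ and even weight $k$. We prove that its Koecher--Maass series is $O(|t|^{n(n+1)/6+\epsilon})$ at the point $k/2+it$. In every degree this is two thirds of the convexity exponent. The same method gives bounds of Weyl strength for Fourier coefficients of cusp forms on the Siegel, Hermitian, quaternionic and exceptional tube domains of rank at least three.
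\end{abstract}

\section{Introduction}

The Hecke $L$-function of an elliptic cusp form is $O(|t|^{1/2+\epsilon})$ on its critical line by the Phragm\'en--Lindel\"of principle. Good \cite{Good2} lowered this to $O(|t|^{1/3+\epsilon})$. An estimate which removes one third of the convexity exponent is called a Weyl bound.

We are concerned with the same question for Siegel modular forms. Let
\[
F(Z)=\sum_{T>0}a(T)e(\tr TZ),\qquad e(x)=\exp(2\pi ix),
\]
be a cusp form of even weight $k$ for $\Sp_{2n}(\Z)$. Hecke's series is now replaced by the Koecher--Maass series
\begin{equation}\label{KM}
D(s)=\sum_{T\bmod \GL_n(\Z)}\frac{a(T)\phi(T)}{\varepsilon(T)(\det T)^s},
\end{equation}
where $\varepsilon(T)$ is the order of the stabiliser of $T$ in $\GL_n(\Z)$. The classical case is $\phi=1$, but we allow any fixed bounded Gr\"o{\ss}encharakter $\phi$ (see Section~\ref{sec:problem}).

The series \eqref{KM} is entire and has a functional equation relating $s$ to $k-s$, see \cite{Maass}. In general it has no Euler product. By the mean square estimate for $a(T)$ in \cite{BR}, it converges absolutely for $\Re s>k/2+(n+1)/4$. The convexity bound is therefore
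\begin{equation}\label{convex}
D(k/2+it)\ll(1+|t|)^{n(n+1)/4+\epsilon}.
\end{equation}
Subconvexity is known for some other zeta functions without Euler product, such as those of Epstein \cite{Blomer} and Shintani \cite{HL}. For general $F$ of degree $n\ge2$ we have found no improvement of \eqref{convex} in the published literature.

Our main result is the Weyl bound in all degrees.

\begin{thm}\label{thm:KM}
For every $n\ge1$ and $\epsilon>0$ we have
\begin{equation}
D(k/2+it)\ll_{F,\phi,\epsilon}(1+|t|)^{n(n+1)/6+\epsilon}.
\end{equation}
\end{thm}

A related problem is to find a saving $c>0$ over Hecke's bound,
\begin{equation}\label{saving}
a(T)\ll(\det T)^{k/2-c+\epsilon}.
\end{equation}
The conjecture of Resnikoff and Salda\~na \cite{RS}, from which certain lifts must be excluded, is $c=(n+1)/4$. For $n=2$, Kohnen \cite{Kohnen} obtained $c=13/36$, and the preprint \cite{deg2} gives $c=5/12$. For $n=3$, Breulmann \cite{Breul} obtained $c=1/4$. For large $n$, the saving of B\"ocherer and Kohnen \cite{BK} has order $1/n$. See also \cite{Assing,Bring}.

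Our argument applies to tube domains $V+i\Omega$, where $V$ is a simple Euclidean Jordan algebra of rank $r$ and dimension $d$. We assume throughout that
\begin{equation}\label{assumption}
r\ne2\quad\text{or}\quad d=3.
\end{equation}

\begin{thm}\label{thm:coeff}
Let $F$ be a cusp form of weight $k$ for an arithmetic group acting on $V+i\Omega$. Its Fourier coefficients satisfy
\begin{equation}
a(T)\ll_{F,\epsilon}(\det T)^{\frac k2-\frac{d}{6r}}\bigl(|T|+|T^{-1}|\bigr)^{\epsilon}.
\end{equation}
\end{thm}

The saving $d/(6r)$ equals $n/6$ for Hermitian forms and $(2n-1)/6$ for quaternionic forms of degree $n\ge3$. It equals $3/2$ on the exceptional domain. For Siegel forms it is $(n+1)/12$, which exceeds the values quoted above when $n\ge3$. For the Siegel and Hermitian modular groups, reduction theory lets us replace the last factor by $(\det T)^\epsilon$, as in \eqref{saving}.

We deduce both theorems from a sixth moment estimate. Let $G$ be the connected automorphism group of the domain, and let $u(x)\in G$ be translation by $x\in V$. Put
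\[
S_\delta(x)=\delta^{-1}\log\det(\one+\delta x),\qquad S_0(x)=\tr x,
\]
\begin{equation}\label{Idef}
I_{\ell,\delta}\Psi(g)=\int_V\Psi\bigl(g\,u(\ell x);x\bigr)\,e\bigl(-\ell S_\delta(x)\bigr)\,dx.
\end{equation}
The amplitude $\Psi(g;x)$ is automorphic in $g$ and supported in $|x|\le1$. Its $C^j$-norm is denoted by $\|\Psi\|_j$.

\begin{thm}\label{thm:moment}
Let $\Gamma$ be any lattice in $G$, and let $0<\eta\le1$ and $\epsilon>0$. There is an integer $j$ such that
\begin{equation}
\|I_{\ell,\delta}\Psi\|_{L^6(\Gamma\backslash G)}\ll\ell^{-d/2+\epsilon}\|\Psi\|_j
\end{equation}
for all amplitudes $\Psi$, all $\ell\ge1$ and all $0\le\delta\le\ell^{-\eta}/4$.
\end{thm}

For $V=\R$ and $\delta=0$, the expression \eqref{Idef} is a twisted horocycle integral. Venkatesh \cite{Venk} bounded such integrals by means of mixing and applied them to Fourier coefficients. Flaminio, Forni and Tanis \cite{FFT} reached the exponent $1/6$ of Good \cite{Good1} by combining a rescaled Sobolev inequality with a count of close returns. Our passage from Theorem~\ref{thm:moment} to pointwise bounds follows the same pattern. In degree one, the Weyl bound is also implied by a sixth moment due to Jutila \cite{Jutila}.

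The new ingredient is that the cancellation comes from curvature, and no spectral theory is used. If $g$ is moved slightly along the opposite parabolic subgroup, then \eqref{Idef} behaves like the Fourier transform of a measure on the surface $\{(y,y^2):y\in V\}$. The decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ}, which extends that of Bourgain and Demeter \cite{BD}, splits the integral into shorter ones with square root cancellation. Each of these is a right translate of an integral of the same type, so the step can be repeated. Decoupling was applied to the Riemann zeta function, in a different way, by Bourgain \cite{Bourgain}.

\section{Description of the problem}\label{sec:problem}

Our reference for Jordan algebras and tube domains is \cite{FK}. For Theorem~\ref{thm:KM} one may take $V$ to be the real symmetric $n\times n$ matrices, with $x\circ y=(xy+yx)/2$. Then $r=n$ and $d=n(n+1)/2$.

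We write $\one$ for the unit of $V$ and $\Omega$ for the open cone of squares. The inner product $\langle x,y\rangle=\tr(x\circ y)$ defines the norm $|x|$. Let
\[
L(x)y=x\circ y,\qquad P(x)=2L(x)^2-L(x^2),
\]
so that $P(x)y=xyx$ for matrices. These operators are self-adjoint, and
\[
\det(P(x)y)=(\det x)^2\det y,\qquad {\det}_VP(x)=(\det x)^{2d/r}.
\]

The group $G$ contains the abelian subgroups $N$ and $\bar N$ of the maps
\[
u(x)z=z+x,\qquad \bar u(c)z=(z^{-1}-c)^{-1}=z+P(z)c+O(|c|^2).
\]
Let $M$ be the subgroup of linear maps in $G$. The Lie algebra is graded as $\mathfrak g=\gn\oplus\mathfrak m\oplus\bar\gn$. The product map $N\times M\times\bar N\to G$ is an open embedding, and in these coordinates the Haar measure is $|{\det}_Vm|^{-1}dx\,dm\,dc$. The identity component of $M$ has the polar decomposition $K\exp L(V)$. Here $K$ is the stabiliser of $\one$, and it acts on $V$ orthogonally.

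Let $\tilde G$ be the universal cover of $G$, and let $\tilde\Gamma$ be the preimage of a lattice $\Gamma$. We lift $u(x)$, $\bar u(c)$, $\exp L(x)$ and $P(q)=\exp(2L(\log q))$, $q\in\Omega$, to $\tilde G$ by the exponential map.

Fix a unitary character $\chi$ of $\tilde\Gamma$. An \emph{amplitude} is a smooth function $\Psi$ on $\tilde G\times V$ such that
\[
\Psi(\gamma g;x)=\chi(\gamma)\Psi(g;x)\quad(\gamma\in\tilde\Gamma),\qquad \Psi(g;x)=0\quad(|x|\ge1),
\]
and all norms $\|\Psi\|_j$ are finite. By $\|\Psi\|_j$ we mean the supremum of all derivatives of order at most $j$. The derivatives in $g$ are taken on the right, along a fixed basis of $\mathfrak g$. Note that $|I_{\ell,\delta}\Psi|$ is a function on $\Gamma\backslash G$.

In Theorem~\ref{thm:coeff} the lattice $\Gamma$ is \emph{arithmetic}, so $\Ad(\Gamma)$ preserves a lattice in a rational form of $\mathfrak g$. As is necessary for a Fourier expansion, we assume that $\Lambda=\{x:u(x)\in\Gamma\}$ is a lattice in $V$. A \emph{cusp form} of weight $k>0$ is a holomorphic $\Lambda$-periodic function $F$ such that $|F(z)|(\det\Im z)^{k/2}$ is bounded and $\Gamma$-invariant. Hecke's argument gives
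\begin{equation}\label{Hecke}
F(z)=\sum_{T\in\Lambda^*\cap\Omega}a(T)e(\langle T,z\rangle),\qquad a(T)\ll(\det T)^{k/2},
\end{equation}
where $\Lambda^*$ is the dual lattice.

Let $J(g,z)$ be the complex Jacobian. For $g\in\tilde G$ put
\[
(F|g)(z)=J(g,z)^{kr/(2d)}F(gz),\qquad \Phi(g)=(F|g)(i\one).
\]
Since $F|\gamma$ and $F$ have the same modulus, $\Phi$ transforms under $\tilde\Gamma$ by a unitary character. The functions $F|g$ are uniformly bounded near $i\one$. By Cauchy's estimates, all right derivatives of $\Phi$ are bounded. Thus $\Phi(g)w(x)$ is an amplitude for any smooth $w$ supported in the unit ball.

In the Siegel case we represent elements of $G$ by symplectic matrices, and we write $m(h)Z=hZh^{\top}$ for $h\in\GL_n(\R)$. For $\Gamma=\Sp_{2n}(\Z)/\{\pm1\}$ and even $k$, the function $\Phi$ is defined on $\Gamma\backslash G$, and
\begin{equation}\label{PhiSiegel}
\Phi(m(h)u(X))=|\det h|^kF\bigl(h(X+i\one)h^{\top}\bigr).
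\end{equation}
A \emph{Gr\"o{\ss}encharakter} is a $\GL_n(\Z)$-invariant function on $\Omega$ which is homogeneous of degree zero and is an eigenfunction of all invariant differential operators.

\section{Notation and preliminary results}

Implied constants may depend on $V$, $\Gamma$, $F$, $\phi$, $\eta$, $\epsilon$ and the orders of derivatives. We identify $V$ with $\R^d$ by an orthonormal basis. We fix a smooth radial function $w\ge0$ on $V$, supported in $|x|<1$, with $\int w=1$.

For a compact set $\B\subset G$ and $g\in G$, let
\[
\mathcal N(g,\B)=\#\bigl(\Gamma\cap g\B\B^{-1}g^{-1}\bigr).
\]
The fibres of the map $g\B\to\Gamma\backslash G$ have at most this many elements. Hence every $f\ge0$ on $\Gamma\backslash G$ satisfies
\begin{equation}\label{unfold}
\int_{\B}f(gb)\,db\le\mathcal N(g,\B)\int_{\Gamma\backslash G}f.
\end{equation}

We first describe how \eqref{Idef} changes under small translations by $M\bar N$. For $v=(v_1,v_2)\in V\times V$ put
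\[
p_\ell(v)=\exp(L(v_1))\,\bar u(v_2/\ell),\qquad [v,y]=\langle v_1,y\rangle+\langle v_2,y^2\rangle.
\]

\begin{lem}\label{lem:change}
There is $c_0>0$ such that for $|v|\le c_0$, $\ell\ge1$ and $0\le\delta\le1/4$,
\begin{equation}\label{change}
I_{\ell,\delta}\Psi(gp_\ell(v))=\int_{|y|\le2}\Psi\bigl(gu(\ell y)b_\ell;\kappa\bigr)\,\rho\;
e\bigl(-\ell S_\delta(y)+\ell[v,y]-\ell E\bigr)\,dy.
\end{equation}
Here $\kappa\in V$, $\rho>0$, $b_\ell\in\tilde G$ and $E\in\R$ are smooth functions of $(y,v)$. They and their derivatives are bounded uniformly in $\ell$ and $\delta$. At $v=0$ they equal $y$, $1$, $1$ and $0$ respectively, and
\begin{equation}\label{Ebound}
\nabla_vE\ll|v|+\delta.
\end{equation}
\end{lem}

\begin{proof}
For $|y|\le2$ and small $v$ we can write
\[
p_1(v)^{-1}u(y)=u(\kappa)b_1^{-1},\qquad b_1=m\,\bar u(c),
\]
where $\kappa$, $m$ and $c$ depend smoothly on $(y,v)$. By continuity the identity lifts to $\tilde G$. The group $M\bar N$ fixes the boundary point $0$, so
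\begin{equation}\label{kappa}
\kappa=p_1(v)^{-1}y=y-v_1\circ y-P(y)v_2+O(|v|^2).
\end{equation}
Conjugation by the dilation $z\mapsto\ell z$ gives
\[
p_\ell(v)u(\ell\kappa)=u(\ell y)b_\ell,\qquad b_\ell=m\,\bar u(c/\ell).
\]
For small $v$, the map $y\mapsto\kappa$ is a diffeomorphism onto a set containing the unit ball. We substitute $x=\kappa$ in \eqref{Idef} and call the Jacobian $\rho$. This gives \eqref{change} with
\[
E=S_\delta(\kappa)-S_\delta(y)+[v,y].
\]
This function is smooth in $(y,v,\delta)$, including at $\delta=0$. Since $\tr(P(y)v_2)=\langle v_2,y^2\rangle$, formula \eqref{kappa} shows that $\nabla_vE$ vanishes when $v=0$ and $\delta=0$. This proves \eqref{Ebound}.
\end{proof}

Consider the symmetric trilinear form $\mathcal T(x,y,z)=\langle x\circ y,z\rangle$. Let $\sigma$ be the largest value of $\dim V_1+\dim V_2+\dim V_3$ over subspaces of $V$ with $\mathcal T(V_1,V_2,V_3)=0$.

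\begin{thm}[Guo, Oh, Zhang, Zorin-Kranich]\label{thm:dec}
Fix $C\ge1$. Let $R\ge1$, and let $\theta$ range over the points of $\Z^d$ with $|\theta|\le CR$. Suppose that $f_\theta\in L^6(V\times V)$ has Fourier support within distance $R^{-2}$ of
\[
\{(y,y^2):|y-\theta/R|\le C/R\}.
\]
Then
\begin{equation}\label{dec}
\Bigl\|\sum_\theta f_\theta\Bigr\|_{L^6}\ll_{C,\epsilon}R^{(\sigma-d)/3+\epsilon}\Bigl(\sum_\theta\|f_\theta\|_{L^6}^6\Bigr)^{1/6}.
\end{equation}
\end{thm}

\begin{proof}
We apply \cite[Theorem 1.1]{GOZZ} with $p=q=6$ to the $d$ coordinates of $y^2$. The exponent given there is
\[
\max_{0\le d',n'\le d}\frac{2d'-\mathfrak d_{d',n'}-(d-n')}{3}.
\]
The number $\mathfrak d_{d',n'}$ is the least value of $d'-\dim V_2$. Here $V_2$ is the common radical of the forms $\langle a,y^2\rangle$, $a\in V_1$, restricted to $V_3$, and the minimum is over subspaces with $\dim V_1=n'$ and $\dim V_3=d'$. For such subspaces $\mathcal T(V_1,V_2,V_3)=0$. Hence the exponent is at most $(\sigma-d)/3$.

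The cited theorem is stated for dyadic cubes in $[0,1]^d$. To reach this setting, split the points $\theta$ into residue classes modulo a large fixed integer. In each class the balls $|y-\theta/R|\le C/R$ lie in distinct cubes of a grid. It remains to translate and dilate $V$, which acts affinely on the surface.
\end{proof}

The next lemma is the only place where \eqref{assumption} is needed. It is an instance of the principle that a semistable tensor has full slice rank, compare \cite{BCC}.

\begin{lem}\label{lem:slice}
We have $\sigma\le2d$. Thus \eqref{dec} holds with the factor $R^{d/3+\epsilon}$.
\end{lem}

\begin{proof}
The case $r=1$ is trivial, so let $r\ge2$. Write $d=r+ar(r-1)/2$. If $x$ has eigenvalues $x_i$, then $L(x)$ has the eigenvalues $x_i$ once each and $(x_i+x_j)/2$, $i<j$, with multiplicity $a$. For $\tr x=0$ this gives
\[
\Tr L(x)=0,\qquad \Tr L(x)^2=\Bigl(1+\frac{a(r-2)}4\Bigr)|x|^2.
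\]
Let $f_1,\dots,f_{d-1}$ be an orthonormal basis of the trace zero subspace. Put $f_0=\lambda\one/\sqrt r$ with $\lambda>0$. For $\alpha\in\R$ and $\tr x=0$ it follows that
\begin{equation}\label{marginal}
\sum_{i,j\ge0}\mathcal T(\alpha f_0+x,f_i,f_j)^2=\mu_0\alpha^2+\mu_1|x|^2,
\end{equation}
where
\[
\mu_0=\frac{\lambda^6+(d-1)\lambda^2}{r},\qquad
\mu_1=(r-2)\Bigl(\frac1r+\frac a4\Bigr)+\frac{2\lambda^2}{r}.
\]
If $r\ge3$, then $\mu_0=\mu_1$ for some $\lambda$. If $r=2$ and $d=3$, then $\mu_0/\mu_1\to1$ as $\lambda\to0$. In both cases we can choose $\lambda$ with $d\mu_->(d-1)\mu_+$, where $\mu_-$ and $\mu_+$ are the smaller and the larger of $\mu_0,\mu_1$.

Give $V$ the inner product for which $f_0,\dots,f_{d-1}$ is orthonormal. By \eqref{marginal}, the Hilbert--Schmidt norm satisfies $\|\mathcal T\|^2\ge d\mu_-$. Suppose that $\mathcal T(V_1,V_2,V_3)=0$. Then $\mathcal T$ is the orthogonal sum of its restrictions to
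\[
V_1^\perp\times V\times V,\qquad V_1\times V_2^\perp\times V,\qquad V_1\times V_2\times V_3^\perp.
\]
By \eqref{marginal} and symmetry, $\|\mathcal T\|^2\le\mu_+\sum_i\dim V_i^\perp$. The integer $\sum_i\dim V_i^\perp$ is therefore at least $d$.
\end{proof}

\begin{rem}
For $r=2$, the form $\mathcal T$ vanishes on the trace zero subspace, so $\sigma\ge3d-3$. The lemma is thus false for $r=2$ and $d\ge4$, and we make no claim for these domains.
\end{rem}

\section{Exact formula for the Koecher--Maass series}\label{sec:exact}

In this section we work in the setting of Theorem~\ref{thm:KM}. Fix a small $\eta>0$. For large $t>0$ put
\[
\tau=\frac{t}{2\pi},\qquad \delta=\frac{\tau^{-\eta}}4,\qquad \ell=\delta\tau,\qquad X=X(x)=\tau(\one+\delta x).
\]
The pair $(\ell,\delta)$ lies in the range of Theorem~\ref{thm:moment}. Define
\begin{equation}\label{Jdef}
\J\Psi(g)=I_{\ell,\delta}\Psi(gu(\tau\one))=\int_V\Psi(gu(X);x)\det(\one+\delta x)^{-it}\,dx.
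\end{equation}
Let $s_0=k/2-it$. Our test function is $f=\J\Psi_t$, where $\Psi_t(g;x)=\Phi(g)w_t(x)$ and
\begin{equation}\label{wt}
w_t(x)=w(x)\det(\one+\delta x)^{k/2}\det\bigl(\one+iX^{-1}\bigr)^{s_0}.
\end{equation}
Since $s_0/\tau\ll1$, all derivatives of $w_t$ are bounded uniformly in $t$. Hence $\|\Psi_t\|_j\ll1$ for each $j$.

\subsection{Properties of the test function}

For a real $n\times n$ matrix $A$, let $Y_A\in\mathfrak m$ be the generator of the subgroup $\lambda\mapsto m(\exp\lambda A)$.

\begin{lem}\label{lem:deriv}
For fixed $Y$ and $A$, each of the operators
\[
Y\quad(Y\in\gn),\qquad t^{-2}Y\quad(Y\in\bar\gn),\qquad \delta\,(Y_A-2it\tr A)
\]
takes $\J\Psi$ to $\J\Psi'$, where $\Psi'$ is an amplitude with $\|\Psi'\|_j\ll\|\Psi\|_{j+1}$ for all $j$.
\end{lem}

\begin{proof}
Applying $Y$ to \eqref{Jdef} amounts to applying $\Ad(u(-X))Y$ to $\Psi$. For $Y\in\gn$ this element equals $Y$. For $Y\in\bar\gn$ it is a polynomial of degree two in $X$. This settles the first two cases.

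For the third, use $m(h)u(X)=u(hXh^{\top})m(h)$ and change variables. We get
\[
\J\Psi(gm(h))=|\det h|^{2it-n-1}\int_V\Psi\bigl(gu(X)m(h);x_h\bigr)\det(\one+\delta x)^{-it}\,dx,
\]
where $\one+\delta x_h=h^{-1}(\one+\delta x)h^{-\top}$. Now differentiate at $h=\one$. The derivative of $\delta x_h$ is a polynomial in $x$ with bounded coefficients, and the claim follows.
\end{proof}

The quotient $\GL_n(\Z)\backslash\GL_n(\R)$ is covered by the Siegel set of matrices
\begin{equation}\label{Siegelset}
h=h_1\,y^{1/2}\,o,\qquad y=\operatorname{diag}(y_1,\dots,y_n),\qquad y_i\ge\tfrac34y_{i+1}>0.
\end{equation}
Here $o\in O(n)$, and $h_1$ is upper unipotent with bounded entries. The Haar measure is
\begin{equation}\label{Haar}
\varpi(y)^{-1}\,dh_1\,do\prod_i\frac{dy_i}{y_i},\qquad \varpi(y)=\prod_{i<j}(y_i/y_j)^{1/2}\gg1.
\end{equation}
We also have $h=y^{1/2}h_0$, with $h_0$ in a fixed compact subset of $\GL_n(\R)$.

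\begin{lem}\label{lem:decay}
For $h$ as in \eqref{Siegelset} and every integer $j\ge0$,
\[
f(m(h))\ll\min\bigl(y_1^{-j},(t^2y_n)^j\bigr).
\]
\end{lem}

\begin{proof}
Let $E_i$ be the $i$-th diagonal matrix unit. The diagonal entries of each $T$ in \eqref{Hecke} are positive integers. Hence the function $\lambda\mapsto\Phi(u(\lambda E_i)g)$ has period $1$ and mean zero, for all $g$. Conjugation by the inversion $Z\mapsto-Z^{-1}$, which lies in $\Gamma$, gives the same for $\bar u(\lambda E_i)$. Both properties pass to $f$, which is an integral of right translates of $\Phi$.

A function of period $1$ and mean zero is bounded by the supremum of its $j$-th derivative. We have
\[
u(\lambda E_1)m(h)=m(h)u(\lambda h^{-1}E_1h^{-\top}),\qquad
\bar u(\lambda E_n)m(h)=m(h)\bar u(\lambda h^{\top}E_nh).
\]
Here $|h^{-1}E_1h^{-\top}|\ll y_1^{-1}$ and $|h^{\top}E_nh|\ll y_n$. Lemma~\ref{lem:deriv} completes the proof.
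\end{proof}

\subsection{Exact formula on the critical line}

By Lemma~\ref{lem:decay}, the period
\[
\mathcal P(s)=\int_{\GL_n(\Z)\backslash\GL_n(\R)}f(m(h))\,\phi\bigl((hh^{\top})^{-1}\bigr)\,|\det h|^{2s-k}\,dh
\]
converges absolutely and is entire in $s$. For $\nu\in\C^n$ put
\[
\Delta_\nu(\xi)=\prod_{j=1}^n\Delta_j(\xi)^{\nu_j-\nu_{j+1}},\qquad \nu_{n+1}=0,
\]
where $\Delta_j$ is the $j$-th leading principal minor. This function extends holomorphically from $\Omega$ to $\Omega+iV$.

\begin{thm}\label{thm:exact}
There are $c_n>0$ and $\nu\in\C^n$, depending only on $n$ and $\phi$, such that $\sum\nu_j=0$ and
\begin{equation}\label{exact}
\mathcal P(s)=c_n(2\pi)^{-ns}\,\mathcal W(s)\,D(s)\prod_{j=1}^n\Gamma\Bigl(s+\nu_j-\frac{j-1}2\Bigr),
\end{equation}
where
\[
\mathcal W(s)=\int_Vw_t(x)\det(\one+\delta x)^{-it}\det(\one-iX)^{-s}\Delta_\nu\bigl((\one-iX)^{-1}\bigr)\,dx.
\]
For large $t$ we have
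\begin{equation}\label{size}
|\mathcal P(s_0)|\asymp t^{-d/2}|D(s_0)|.
\end{equation}
\end{thm}

\begin{proof}
By \eqref{PhiSiegel} we have $f(m(h))=|\det h|^k\sum_Ta(T)W(h^{\top}Th)$, where
\[
W(\xi)=\int_Vw_t(x)\det(\one+\delta x)^{-it}\exp\bigl(-2\pi\tr\xi(\one-iX)\bigr)\,dx.
\]
The function $W$ is invariant under conjugation by $O(n)$, because $w_t$ is. Also $W(\xi)\ll\exp(-2\pi\tr\xi)$.

Let $\Re s$ be large. We unfold the sum over each class of $T$, replace $h$ by $T^{-1/2}h$, and put $\xi=hh^{\top}$. With a suitably normalised invariant measure $d^*\xi$, this gives
\[
\mathcal P(s)=\sum_{T\bmod\GL_n(\Z)}\frac{a(T)}{\varepsilon(T)(\det T)^s}
\int_\Omega W(\xi)\,\phi\bigl(T^{1/2}\xi^{-1}T^{1/2}\bigr)(\det\xi)^s\,d^*\xi.
\]
By the mean value property of joint eigenfunctions, the average of $\phi(T^{1/2}\xi^{-1}T^{1/2})$ over the $O(n)$-conjugates of $\xi$ is $\phi(T)$ times a spherical function independent of $T$. Every spherical function is the $O(n)$-average of some $\Delta_\nu$. See \cite[Chapter IV]{Helg} for both facts. Homogeneity forces $\sum\nu_j=0$. We may therefore replace $\phi(T^{1/2}\xi^{-1}T^{1/2})$ by $\phi(T)\Delta_\nu(\xi)$.

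For $Z\in\Omega+iV$ we have, by \cite[Chapter VII]{FK},
\[
\int_\Omega e^{-\tr\xi Z}\Delta_\nu(\xi)(\det\xi)^s\,d^*\xi
=c_n\Delta_\nu(Z^{-1})(\det Z)^{-s}\prod_{j=1}^n\Gamma\Bigl(s+\nu_j-\frac{j-1}2\Bigr).
\]
This proves \eqref{exact} for large $\Re s$, and analytic continuation gives the general case.

It remains to take $s=s_0$. From $\one-iX=-iX(\one+iX^{-1})$ and \eqref{wt} we obtain
\[
\mathcal W(s_0)=e^{\pi ins_0/2}\tau^{-ns_0}\int_Vw(x)\Delta_\nu\bigl((\one-iX)^{-1}\bigr)\,dx.
\]
At $x=0$ the matrix $(\one-iX)^{-1}$ is scalar, so $\Delta_\nu$ takes the value $1$. As $x$ varies in the unit ball, each minor changes by a factor $1+O(\delta)$. The last integral is thus $1+O(\delta)$, and
\[
|\mathcal W(s_0)|\asymp e^{\pi nt/2}t^{-nk/2}.
\]
By Stirling's formula, the product of Gamma functions in \eqref{exact} has modulus of order $e^{-\pi nt/2}t^{nk/2-n(n+1)/4}$. This proves \eqref{size}.
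\end{proof}

\section{Proof of Theorems \ref{thm:KM} and \ref{thm:coeff}}

In this section we assume Theorem~\ref{thm:moment}.

\subsection{Koecher--Maass series}

Replacing $F(Z)$ by $\overline{F(-\bar Z)}$ and $\phi$ by $\bar\phi$ turns $D(s)$ into $\overline{D(\bar s)}$. So it suffices to bound $D(s_0)$ for large $t>0$. We keep the notation of Section~\ref{sec:exact}. In exponents, $O(\eta)$ means at most $\eta$ times a constant depending only on $n$. Let
\[
\B=\{u(x)m(h)\bar u(c):\ |x|\le1,\ \|h-\one\|\le\delta,\ |c|\le t^{-2}\}.
\]

\begin{lem}\label{lem:point}
For all $g\in G$ we have $f(g)\ll t^{-d/6+O(\eta)}\mathcal N(g,\B)^{1/6}$.
\end{lem}

\begin{proof}
We apply the Sobolev inequality, with exponent $6$, three times in succession. It is used for functions of the form
\[
x\mapsto\J\Psi(gu(x)),\qquad h\mapsto\J\Psi(gm(h))(\det h)^{-2it},\qquad c\mapsto\J\Psi(g\bar u(c)),
\]
on balls of radius $1$, $\delta$ and $t^{-2}$ respectively. After rescaling these balls to unit size, the invariant derivatives are exactly the operators of Lemma~\ref{lem:deriv}. Consequently,
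\[
|f(g)|^6\ll\delta^{-n^2}t^{2d}\sum_{\Psi'}\int_\B|\J\Psi'(gb)|^6\,db.
\]
The sum is over $O(1)$ amplitudes, which do not depend on $g$ and satisfy $\|\Psi'\|_j\ll1$ for each $j$. By \eqref{unfold} and Theorem~\ref{thm:moment}, the right-hand side is
\[
\ll\delta^{-n^2}t^{2d}\ell^{-3d+\eta}\mathcal N(g,\B)\ll t^{-d+O(\eta)}\mathcal N(g,\B).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:count}
Let $h$ be as in \eqref{Siegelset}, and suppose that
\begin{equation}\label{range}
y_1\le t^\eta,\qquad y_n\ge t^{-2-\eta}.
\end{equation}
Then $\mathcal N(m(h),\B)\ll t^{O(\eta)}\varpi(y)^2$.
\end{lem}

\begin{proof}
The matrices in $\B\B^{-1}$ are bounded and have lower left block $O(t^{-2})$. This remains true after conjugation by $m(h_0)$. So the $(i,j)$ entries of the four blocks of an element of $m(h)\B\B^{-1}m(h)^{-1}$ are bounded, up to a constant, by
\[
\begin{pmatrix}(y_i/y_j)^{1/2}&(y_iy_j)^{1/2}\\ t^{-2}(y_iy_j)^{-1/2}&(y_j/y_i)^{1/2}\end{pmatrix}.
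\]
There are $O(\varpi(y))$ integral choices for each diagonal block. By \eqref{range}, the entries of the other two blocks are $O(t^\eta)$.
\end{proof}

We now estimate $\mathcal P(s_0)$ by integrating $|f(m(h))|$ over the Siegel set. For $Q\ge t^\eta$, the part where
\[
Q<\max\bigl(y_1,(t^2y_n)^{-1}\bigr)\le2Q
\]
has measure $O(\log^n(tQ))$. By Lemma~\ref{lem:decay} and dyadic summation, the complement of \eqref{range} contributes $O(t^{-d})$.

By Lemmas \ref{lem:point} and \ref{lem:count} and by \eqref{Haar}, the region \eqref{range} contributes
\[
\ll t^{-d/6+O(\eta)}\int\varpi(y)^{-2/3}\prod_i\frac{dy_i}{y_i}\ll t^{-d/6+O(\eta)}(\log t)^n.
\]
It follows from \eqref{size} that $D(s_0)\ll t^{d/3+O(\eta)}$. Since $d/3=n(n+1)/6$ and $\eta$ is arbitrary, Theorem~\ref{thm:KM} is proved.

\subsection{Fourier coefficients}

We return to a general tube domain. Fix $T\in\Lambda^*\cap\Omega$ and put
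\[
H=2+|T|+|T^{-1}|,\qquad \ell=H^A,\qquad g=P(T^{-1/2}),
\]
where $A$ is a large constant depending only on $V$ and $\Gamma$. The operator $g$ is self-adjoint, $gT=\one$, and $\|g^{\pm1}\|\le H$. Let $\Psi$ be the amplitude $\Phi\cdot w$. We now use the box
\[
\B=\{u(\ell x)\,o\,p_\ell(v/\ell):\ |x|\le1,\ o\in K,\ |v|\le1/20\}.
\]
Its volume is of order $\ell^d\cdot\ell^{-d}\cdot\ell^{-2d}=\ell^{-2d}$.

\begin{lem}\label{lem:lower}
For every $b\in\B$,
\[
(\det T)^{-k/2}|a(T)|\ll|I_{\ell,0}\Psi(gb)|+H^{d+1}/\ell.
\]
\end{lem}

\begin{proof}
Let $b=u(\ell x)\,o\,p_\ell(v/\ell)$, with any lift of $o$ to $\tilde G$. Lemma~\ref{lem:change} with $\delta=0$ gives
\[
I_{\ell,0}\Psi(gb)=\int_V\Phi\bigl(gu(\ell x+\ell oy)o\bigr)w(y)\,e\bigl(-\ell\tr y+[v,y]\bigr)\,dy+O(1/\ell).
\]
Right translation by $o$ multiplies $\Phi$ by a constant of modulus one. For $z\in V$,
\[
\Phi(gu(z))=(\det T)^{-k/2}\sum_{T'}a(T')\,e\bigl(\langle gT',z+i\one\rangle\bigr).
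\]
We insert this expansion. The term $T'=T$ has modulus $\gg(\det T)^{-k/2}|a(T)|$, because $\Re e([v,y])\ge1/2$ on the support of $w$.

The points $\xi=gT'$ are separated by $\gg1/H$. The term with $\xi\ne\one$ contains the factor $e(\ell\langle\xi-\one,oy\rangle)$, so one integration by parts saves $O(H/\ell)$. By \eqref{Hecke}, these terms contribute
\[
\ll\frac H\ell\sum_\xi(\det\xi)^{k/2}\exp(-2\pi\tr\xi)\ll\frac{H^{d+1}}{\ell}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:count2}
We have $\mathcal N(g,\B)\ll\ell^d(\det T)^{-d/r}$.
\end{lem}

\begin{proof}
An element of $\B\B^{-1}$ has the form $u(\ell x)\,m\,\bar u(c)\,u(-\ell x')$. Here $|x|,|x'|\le1$, the element $m\in M$ is within $O(1/\ell)$ of $K$, and $|c|\ll\ell^{-2}$. Thus every $\gamma$ to be counted has the form
\[
\gamma=u(\ell gx)\,m_1\,\bar u(c_1)\,u(-\ell gx'),\qquad m_1=gmg^{-1},
\]
with $\|m_1^{\pm1}\|\ll H^2$ and $|c_1|\ll H\ell^{-2}$.

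We first show that $c_1=0$. Let $\mathcal K$ be the Killing form, and let $Y,Y'$ run over a fixed basis of $\Lambda$, viewed inside $\gn$. These are rational vectors of $\mathfrak g$, being logarithms of unipotent elements of $\Gamma$. By arithmeticity, the numbers $\mathcal K(\Ad(\gamma)Y,Y')$ are rational with bounded denominators. On the other hand, $N$ acts trivially on $\gn$, and only $\bar\gn$ pairs non-trivially with $\gn$. Viewing $c_1$ in $\bar\gn$, we get
\[
\mathcal K(\Ad(\gamma)Y,Y')=\tfrac12\mathcal K\bigl(\Ad(m_1)\operatorname{ad}(c_1)^2Y,Y'\bigr)\ll H^4\ell^{-4}.
\]
For large $A$ these numbers vanish, so $\operatorname{ad}(c_1)^2$ is zero on $\gn$. Up to a non-zero constant, this map is $P(c_1)$. Hence $c_1^2=P(c_1)\one=0$, and $c_1=0$.

So $\gamma$ is the affine map $z\mapsto m_1z+\ell g(x-mx')$. It normalises $\Gamma\cap N$. Therefore $m_1$ preserves $\Lambda$, and its adjoint $m_1^*$ preserves $\Lambda^*$. Moreover,
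\[
m_1^*T=g^{-1}m^*\one=T+O(H/\ell),
\]
which forces $m_1^*T=T$. The stabiliser of $T$ in the linear automorphism group of $\Omega$ is compact. Thus $m_1$ lies in a finite subgroup of $\GL(\Lambda)$, and such subgroups have order $O_d(1)$.

Given $m_1$, the translation part of $\gamma$ lies in one coset of $\Lambda$. It also lies in the image under $g$ of a ball of radius $\asymp\ell$. This ellipsoid has volume $O(\ell^d(\det T)^{-d/r})$ and contains a ball of radius $\gg\ell/H$. The lemma follows.
\end{proof}

By \eqref{unfold}, Lemma~\ref{lem:count2} and Theorem~\ref{thm:moment}, some $b\in\B$ satisfies
\[
|I_{\ell,0}\Psi(gb)|^6\ll\ell^{2d}\cdot\ell^d(\det T)^{-d/r}\cdot\ell^{-3d+\epsilon}=(\det T)^{-d/r}H^{A\epsilon}.
\]
Since $\det T\le H^r$, we have $H^{d+1}/\ell\le(\det T)^{-d/(6r)}$ for large $A$. Theorem~\ref{thm:coeff} now follows from Lemma~\ref{lem:lower}.

\section{Proof of Theorem \ref{thm:moment}}

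Fix $\eta$. Call $\alpha$ \emph{admissible} if, for some $j$,
\[
\|I_{\ell,\delta}\Psi\|_{L^6(\Gamma\backslash G)}\ll\ell^{-\alpha}\|\Psi\|_j
\]
for all amplitudes $\Psi$, all $\ell\ge1$ and all $0\le\delta\le\ell^{-\eta}/4$. The value $\alpha=0$ is admissible because $\Gamma\backslash G$ has finite volume. For the same reason we may assume that $\ell$ is large.

Put $R=\ell^{\eta/6}$, so that
\begin{equation}\label{Rcond}
R^6\le\ell,\qquad R^3\delta\le1.
\end{equation}
Fix $\omega\in C_c^\infty(V)$ with $\sum_{\theta\in\Z^d}\omega(x-\theta)=1$, and let
\[
\Psi_\theta(g;x)=\Psi(g;x)\,\omega(Rx-\theta).
\]
Then $\Psi=\sum_\theta\Psi_\theta$, where $\theta$ runs over the $O(R^d)$ points with $|\theta|\le2R$.

\begin{lem}\label{lem:step}
For $0<\epsilon<1$ and sufficiently large $j$ we have
\[
\|I_{\ell,\delta}\Psi\|_{L^6(\Gamma\backslash G)}^6\ll
R^{2d+\epsilon}\sum_\theta\|I_{\ell,\delta}\Psi_\theta\|_{L^6(\Gamma\backslash G)}^6+\ell^{-6d}\|\Psi\|_j^6.
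\]
\end{lem}

\begin{proof}
Let $\psi$ be smooth and supported in the unit ball of $V\times V$, with $\int|\psi|^6=1$. For a given $g$ put
\[
f_\theta(v)=\psi(v)\,I_{\ell,\delta}\Psi_\theta\bigl(g\,p_\ell(R^3v/\ell)\bigr).
\]
Since $R^3/\ell\le\ell^{-1/2}$, Lemma~\ref{lem:change} applies and gives
\begin{equation}\label{ftheta}
f_\theta(v)=\int_{|y|\le2}A_\theta(y,v)\,e\bigl(R^3[v,y]\bigr)\,dy,
\end{equation}
\[
A_\theta(y,v)=\psi(v)\,\Psi\bigl(gu(\ell y)b_\ell;\kappa\bigr)\,\omega(R\kappa-\theta)\,\rho\;e\bigl(-\ell S_\delta(y)-\ell E\bigr).
\]
The functions $\kappa$, $\rho$, $b_\ell$ and $E$ are evaluated at $(y,R^3v/\ell)$. As $\kappa-y\ll R^3/\ell\le R^{-3}$, the function $A_\theta$ vanishes unless $|y-\theta/R|\ll1/R$.

We claim that $A_\theta$ does not oscillate in $v$. The $v$-derivatives of $R\kappa$ of positive order are $O(R^4/\ell)$. By \eqref{Ebound}, the first $v$-derivatives of $\ell E$ are $O(R^6/\ell+R^3\delta)$. Its higher $v$-derivatives are $O(R^6/\ell)$. All these quantities are bounded, by \eqref{Rcond}. Hence the $v$-derivatives of $A_\theta$ of order at most $j$ are $O(\|\Psi\|_j)$. Its Fourier transform in $v$ therefore satisfies
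\[
\widehat A_\theta(y,\xi)\ll(1+|\xi|)^{-j}\|\Psi\|_j,
\]
uniformly in $g$, $y$ and $\theta$.

Define $f_\theta^\flat$ by \eqref{ftheta}, after removing the frequencies $|\xi|>R$ from $A_\theta$. For large $j$, the inequalities of Minkowski and Hausdorff--Young give
\begin{equation}\label{tail}
\|f_\theta-f_\theta^\flat\|_{L^6(V\times V)}\ll R^{2d-j}\|\Psi\|_j\le\ell^{-2d}\|\Psi\|_j.
\end{equation}
The function $f_\theta^\flat(v/R^3)$ has Fourier support within $R^{-2}$ of the points $(y,y^2)$ with $|y-\theta/R|\ll1/R$. So Theorem~\ref{thm:dec} and Lemma~\ref{lem:slice} apply to these functions. Undoing the dilation and using \eqref{tail}, we obtain
\[
\int_{V\times V}\Bigl|\sum_\theta f_\theta(v)\Bigr|^6dv\ll
R^{2d+\epsilon}\sum_\theta\int_{V\times V}|f_\theta(v)|^6\,dv+\ell^{-6d}\|\Psi\|_j^6.
\]
Finally we integrate over $g\in\Gamma\backslash G$ and interchange the integrals. The translation by $p_\ell(R^3v/\ell)$ disappears, because the measure is right invariant. This proves the lemma.
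\end{proof}

\begin{lem}\label{lem:rescale}
If $\alpha$ is admissible, then for some $j$, uniformly in $\theta$,
\[
\|I_{\ell,\delta}\Psi_\theta\|_{L^6(\Gamma\backslash G)}\ll R^{-d}(\ell/R)^{-\alpha}\|\Psi\|_j.
\]
\end{lem}

\begin{proof}
Put $x_\theta=\theta/R$ and $q=(\one+\delta x_\theta)^{1/2}$. The eigenvalues of $q^2$ lie in $[1/2,3/2]$, so $P(q)$ stays in a fixed compact set. Let $C$ be a large constant, and put
\[
R_1=R/C,\qquad \ell_1=\ell/R_1,\qquad \delta_1=\delta/R_1.
\]
For large $\ell$ we have $1\le R_1\le\ell$. Hence $\ell_1\ge1$ and $\delta_1\le\ell_1^{-\eta}/4$.

In \eqref{Idef} we substitute $x=x_\theta+P(q)x'/R_1$. Then $\one+\delta x=P(q)(\one+\delta_1x')$, and so
\[
\ell S_\delta(x)=\ell S_\delta(x_\theta)+\ell_1S_{\delta_1}(x').
\]
This also holds for $\delta=0$. Furthermore,
\[
u(\ell x)=u(\ell x_\theta)\,P(q)\,u(\ell_1x')\,P(q)^{-1}.
\]
It follows that
\[
|I_{\ell,\delta}\Psi_\theta(g)|=R_1^{-d}\,{\det}_VP(q)\,\bigl|I_{\ell_1,\delta_1}\Psi'_\theta\bigl(gu(\ell x_\theta)P(q)\bigr)\bigr|,
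\]
where
\[
\Psi'_\theta(g;x')=\Psi\bigl(gP(q)^{-1};x_\theta+P(q)x'/R_1\bigr)\,\omega\bigl(CP(q)x'\bigr).
\]
For large $C$ this function vanishes when $|x'|\ge1$. It is thus an amplitude, and $\|\Psi'_\theta\|_j\ll\|\Psi\|_j$. Right invariance of the measure and the admissibility of $\alpha$ give the result.
\end{proof}

Let $\alpha<d/2$ be admissible. Since there are $O(R^d)$ values of $\theta$, Lemmas \ref{lem:step} and \ref{lem:rescale} give
\[
\|I_{\ell,\delta}\Psi\|_{L^6(\Gamma\backslash G)}\ll\bigl(R^{-d/2+\epsilon}(\ell/R)^{-\alpha}+\ell^{-d}\bigr)\|\Psi\|_j.
\]
As $R=\ell^{\eta/6}$, every number smaller than
\[
\alpha+\frac\eta6\Bigl(\frac d2-\alpha\Bigr)
\]
is admissible. Starting from $\alpha=0$, finitely many repetitions bring us within any given $\epsilon$ of $d/2$. This proves Theorem~\ref{thm:moment}.

\end{document}
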